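\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\st}{\operatorname{st}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\step}[1]{\medskip\noindent\textbf{[#1]}}

\begin{document}
\title[Cellular decompositions and the product with a line]{A cellular decomposition of four-space whose product with a line is not a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a cellular upper semicontinuous decomposition $G$ of $\R^4$, with finite dimensional quotient, such that $(\R^4/G)\times\R$ is not a manifold. The construction works in $\R^n$ for every $n\ge4$. Thus the generalized R.~L.~Moore problem, in its original cellular form, has a negative answer in all dimensions above three.
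\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A wild submanifold becomes locally flat when the ambient manifold is multiplied by a line. Edwards \cite{E1} uses this to bring wild embeddings within reach of his regular neighborhood theory. He also observes that finite dimensional cell-like images of manifolds acquire mapping cylinder neighborhoods after stabilization. How much stabilization does such an image need before it is a manifold again? Two lines always suffice. The generalized Moore problem asks whether one does. We show that it does not, even when the manifold is $\R^4$ and all point inverses are cellular.

The obstruction comes from the order of the line. Two disjoint discs in $X\times\R$ determine a sign wherever they pass over nearly the same point of $X$, namely which disc is higher. We build $X$ as an inverse limit of spheres in such a way that these signs can be carried from each stage to the previous one, where they cannot exist.

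To carry them we force every disc to send out long feelers, and we compare two distant sheets along their feelers. The result might depend on the route taken. But an element of finite order acts trivially on a linearly ordered set, so the route is immaterial if the local fundamental groups are generated by torsion.

Two features of the theorem require further devices. In dimension four the cross-sections of our feelers carry rational homology, and their loops become products of torsion elements only in adjacent layers (\S6). For cellularity, each point must be avoidable by discs. We therefore leave holes in the system of feelers, and afterwards route the signs around them (\S\S7 and 9).

Earlier work is discussed in \S3, after the definitions.

\section{Notation, definitions and some examples}

Throughout, $n\ge4$, $M=S^n=\R^n\cup\{\infty\}$ has its round metric, and $D$ is the unit disc in $\R^2$. Open balls are written $B(x,R)$, and $\st\sigma$ is the open star of a simplex $\sigma$. The \emph{$c$-diameter} of a set is the diameter of its image under the map $c$.

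A loop is \emph{neutral} in a space if its class is a product of elements of finite order in the fundamental group. This property is preserved by products, conjugation and continuous maps. A $2\times2$ matrix of signs is \emph{alternating} if each row and each column contains both signs.

We use the following standard \emph{crossing fact}. If $\lambda_1,\lambda_2:[0,1]\to[0,1]$ are maps fixing $0$ and $1$, then $\{(t,t'):\lambda_1(t)=\lambda_2(t')\}$ contains a connected set joining $(0,0)$ to $(1,1)$. (The function $\lambda_1(t)-\lambda_2(t')$ is $\ge0$ on one boundary arc between these corners and $\le0$ on the other.)

\begin{definition}
A \textbf{stage} $(c,b,\eta)$ consists of a number $\eta>0$ and maps $c:M\to\Omega$, $b:\Omega\to D$, where $\Omega$ is $D$ or $M$. Writing $\theta=bc$, we require:
\begin{itemize}
\item[(G1)] $|\theta(\infty)|=1$, and sets of diameter $\le1000\eta$ have $b$-diameter $<1/100$;
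\item[(G2)] for $x\in\Omega$ and $R\le20\eta$, the set $c^{-1}B(x,R)$ lies in one path component of $c^{-1}B(x,R+\eta)$, and its loops are neutral there.
\end{itemize}
\end{definition}

\begin{definition}
Let $0<s\le1/10$. An \textbf{$s$-separation} of a stage consists of maps $f_1,f_2:D\to M$ and a locally constant function $\sg:Z\to\{+,-\}$ on
\[
Z=\{(p,q)\in D\times D: d(cf_1(p),cf_2(q))<\eta\},
\]
such that
\begin{itemize}
\item[(S1)] $|\theta f_i(z)-z|\le s$ for $z\in\partial D$ and $i=1,2$;
\item[(S2)] $\sg(p,q)=+$ if $|\theta f_1(p)|\ge\frac12+s$, and $\sg(p,q)=-$ if $|\theta f_1(p)|\le\frac12-s$;
\item[(S3)] if $\{p_1,p_2\}\times\{q_1,q_2\}\subset Z$, the matrix $(\sg(p_k,q_l))$ is not alternating.
\end{itemize}
\end{definition}

\begin{example}[Heights]\label{heights}
Let $h_1,h_2:D\to\R$ be maps with $h_1(p)\ne h_2(q)$ for all $(p,q)\in Z$. The sign of $h_1(p)-h_2(q)$ is locally constant on $Z$. It satisfies (S3), since an alternating matrix would give a cycle of four strict inequalities.
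\end{example}

\begin{example}[The first stage]\label{first}
Let $c_0:S^n\to D$ be an orthogonal projection with $|c_0(\infty)|=1$, and let $\eta_0=10^{-6}$. Preimages of balls are simply connected, so $(c_0,\mathrm{id},\eta_0)$ is a stage.

It has no $s$-separation. Given one, approximate the maps $c_0f_i$ closely by PL maps, and take a generic radial segment from radius $0.3$ to radius $0.7$. By (S1) both maps have degree one over the segment. So each preimage of the segment contains an arc whose image runs from one end to the other. The crossing fact gives a connected subset of $Z$ on which, by (S2), both signs occur.
\end{example}

\section{Statement of results; general remarks}

\begin{theorem}[Main Theorem]\label{main}
For every $n\ge4$ there is a cellular upper semicontinuous decomposition $G$ of $\R^n$, trivial outside a compact set, such that $\R^n/G$ is finite dimensional and $(\R^n/G)\times\R$ fails the disjoint discs property. In particular, $(\R^n/G)\times\R$ is not a manifold.
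\end{theorem}

The disjoint discs property says that any two maps of $D$ can be approximated by maps with disjoint images. Every manifold of dimension $\ge5$ has it. The theorem is obtained by iterating the following lemma.

\begin{lemma}[Refinement Lemma]\label{refine}
Let $(c,b,\eta)$ be a stage and let $0<\epsilon<1/100$. For every sufficiently small $\eta'>0$ there is a map $c':M\to M$ fixing $\infty$ such that $(c',bc,\eta')$ is a stage, and:
\begin{itemize}
\item[(i)] $c'$ is homotopic to the identity along tracks of $c$-diameter $\le30\eta$;
\item[(ii)] for every $f:D\to M$ and $x\in M$ there is $f':D\to M$ such that $d(cf,cf')<\eta$ and $c'f'(D)$ misses $B(x,100\eta')$;
\item[(iii)] if the new stage has an $s$-separation and $s+\epsilon\le1/10$, then the old stage has an $(s+\epsilon)$-separation.
\end{itemize}
\end{lemma}

The problem goes back to Bing's discovery \cite{Bi} that the product of his dogbone space with a line is $\R^4$. Many positive results followed, among them that of Edwards and Miller \cite{EM} for closed $0$-dimensional decompositions of $\R^3$. Daverman \cite{Da}, using Edwards' approximation theorem \cite{E2}, proved that $(\R^n/G)\times\R^2\approx\R^{n+2}$ for every cell-like decomposition with finite dimensional quotient. Theorem \ref{main} shows that this is sharp. Daverman and Halverson \cite{DH} characterized the spaces for which one line suffices by a property of path concordances. Halverson and Repov\v s \cite{HR} survey both the cellular and the cell-like form of the problem, and it is recorded as open in \cite{VG}.

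Several of our tools are borrowed. Trapping discs by links of small codimension two manifolds is the method of Antoine and Blankinship \cite{Bl}. Dragging such links about, so that every disc becomes large, is the idea behind the ghastly spaces of Daverman and Walsh \cite{DW}. The models of \S5 are a variant of the Kan--Thurston construction \cite{KT}. The connection between orderability and embedding covering spaces in a product with $\R$ appears in Farrell \cite{Fa}. Our inverse limit resembles that of \cite{BFMW}, but the $UV^1$ approximation theorem used there needs dimension $\ge5$, and we do not use it.

Besides standard PL topology and obstruction theory, we quote four results.
\begin{itemize}
\item[(A)] There is a functor $\mathcal A$ from groups to acyclic groups, with a natural injection $\Gamma\to\mathcal A(\Gamma)$ \cite[Theorem 5.5]{BDH}.
\item[(B)] A surjection of compact polyhedra whose point inverses are simply connected polyhedra induces isomorphisms on $\pi_0$ and $\pi_1$ over every open set \cite{Sm}.
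\item[(C)] A finite dimensional cell-like image of a compact manifold is an ANR, and the map is a homotopy equivalence over every open set \cite{La}.
\item[(D)] A cell-like set $F\subset S^n$, $n\ge4$, is cellular if each neighborhood $U$ of $F$ contains a neighborhood $V$ such that loops in $V-F$ contract in $U-F$. See \cite{Mc,La}, and \cite{Fr,Re} for $n=4$.
\end{itemize}

\section{Proof that the Refinement Lemma implies the Main Theorem}

Begin with Example \ref{first}. Apply the lemma with $\epsilon=2^{-j}/200$ to obtain stages $(c_j,c_0\cdots c_{j-1},\eta_j)$ for $j\ge1$. Choose $\eta_j$ so small that, for all $i<j$,
\begin{equation}\label{small}
\text{sets of diameter}\le1000\eta_j\text{ have }(c_i\cdots c_{j-1})\text{-diameter}<2^{-j}\eta_i .
\end{equation}
By (iii) and Example \ref{first}, no stage has a $\frac1{20}$-separation.

Let $X$ be the inverse limit of $D\xleftarrow{c_0}M\xleftarrow{c_1}M\leftarrow\cdots$, with coordinate maps $\xi_j=c_j\xi_{j+1}$. Then $\dim X\le n$. By \eqref{small}, sets of $\xi_j$-diameter $\le1000\eta_j$ become uniformly small in $X$ as $j\to\infty$. By (i) and \eqref{small}, the maps $c_jc_{j+1}\cdots c_k$ converge uniformly as $k\to\infty$. Their limits are the coordinates of a map $\pi:M\to X$ with
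\[
d(\xi_j\pi,c_j)\le31\eta_j .
\]
Every $c_j$ is onto (for $j\ge1$ it has degree one), so $\pi$ is onto.

\step{The map $\pi$ is cell-like.} Let $F=\pi^{-1}(x)$. Deform $F$ to $c_{j+1}(F)$ by (i), and then contract this set in $B(\xi_{j+1}x,32\eta_{j+1})$. The whole contraction lies in $c_j^{-1}B(\xi_jx,100\eta_j)$. For large $j$ this set is inside any given neighborhood of $F$.

\step{Its point inverses are cellular.} Given $\phi:D\to X$ and $x\in X$, apply (ii), with $c'=c_{j+1}$, to the map $\xi_{j+1}\phi$ and the point $\xi_{j+1}x$. The resulting map $\pi f'$ misses $x$, and $d(\xi_j\pi f',\xi_j\phi)\le32\eta_j$. So $\phi$ can be approximated by maps missing $x$. Since $X$ is an ANR, loops in $X-x$ close to $x$ bound small discs in $X-x$. By (C) and (D), $F$ is cellular.

\step{Two discs which cannot be separated.} Put $X^\circ=\{|\xi_0|<0.98\}$. Choose $e:D\to M$ with $c_0e(z)=0.97z$, and let $\phi=\pi e$. Consider the maps
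\[
(\phi,\ |\xi_0\phi|-\tfrac12),\quad(\phi,\ 0):\ D\to X^\circ\times\R .
\]
Suppose they have disjoint approximations $(\phi_1,h_1)$ and $(\phi_2,h_2)$, within $1/100$ both in $\xi_0$ and in height. Put $f_i=\xi_{j+1}\phi_i$, so that $c_jf_i=\xi_j\phi_i$. For large $j$, compactness gives $h_1(p)\ne h_2(q)$ whenever $d(c_jf_1(p),c_jf_2(q))<\eta_j$. By Example \ref{heights}, the sign of $h_1(p)-h_2(q)$ is then a $\frac1{20}$-separation of stage $j$, which is impossible.

\medskip
Finally let $G$ consist of the sets $\pi^{-1}(x)$ with $|\xi_0x|\le0.98$, none of which contains $\infty$, together with the remaining points of $\R^n$. This decomposition is cellular and upper semicontinuous. Its quotient is the union of a closed subset of $X$ and an open subset of $\R^n$, so it is finite dimensional. It contains $X^\circ$ as an open subset. \qed

\section{Acyclic models}

Call a CW pair $(E,A)$ \emph{universally injective} if, for every map $A\to Y$ to a CW complex, the inclusion $Y\to Y\cup_AE$ is injective on $\pi_1$ at all base points. The property is preserved by pushouts and by composition of inclusions. It passes from $(E,A)$ to $(E',A)$ whenever there is a map $E'\to E$ fixing $A$.

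The pairs $(\sigma,\partial\sigma)$ with $\dim\sigma\le1$ are universally injective. So are the following mapping cylinders, relative to their domains.
\begin{itemize}
\item[(a)] That of $A\to K(\mathcal A(\pi_1A),1)$, for $A$ connected. By naturality, the fundamental group of the pushout maps to $\mathcal A(\pi_1Y)$, in which $\pi_1Y$ embeds.
\item[(b)] That of the map $S^1\to K(\Z/2*\Z/2,1)$ representing the product of the two generators. If the circle goes to $y\in\pi_1Y$, the group of the pushout maps to the amalgam of $\pi_1Y$ with the dihedral group $\langle y\rangle\rtimes\Z/2$.
\end{itemize}

Let $(T,T_0)$ be a finite simplicial pair. We build a complex $\mathcal E=\bigcup_\sigma\mathcal E_\sigma$ by induction on dimension. If $\sigma\in T_0$ or $\dim\sigma\le1$, let $\mathcal E_\sigma=\sigma$. Otherwise let $\mathcal E_\sigma$ be the cylinder (a) on $A=\mathcal E_{\partial\sigma}$, the union of the pieces over the proper faces. For each $\sigma$ of the second kind, attach $2$-cells to $\mathcal E_\sigma$ which kill its fundamental group. We say that these cells \emph{belong to} $\sigma$. Call the result $\mathcal E^+$, and let $\mathcal E^+_\sigma$ consist of $\mathcal E_\sigma$ and the cells belonging to $\sigma$ or to its faces.

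\begin{lemma}\label{model}
There is a map $\psi:|T|\to\mathcal E^+$, equal to the identity on $|T_0|$, with $\psi(\sigma)\subset\mathcal E_\sigma^+$ for all $\sigma$.
\end{lemma}

\begin{proof}
Choose a map $\mathcal E\to|T|$ which fixes $|T_0|$ and takes each $\mathcal E_\sigma$ into $\sigma$. Let $C=\bigcup C_\sigma$ be its mapping cylinder. Each $\mathcal E_\sigma$ is acyclic, so Mayer--Vietoris gives $H_*(C_\sigma,\mathcal E_\sigma\cup C_{\partial\sigma})=0$. Each $\mathcal E^+_\sigma$ is simply connected. Hence there is no obstruction to extending the inclusion $\mathcal E\to\mathcal E^+$ over the successive $C_\sigma$ with values in $\mathcal E_\sigma^+$, using the projection over $T_0$. Restrict the extension to $|T|$.
\end{proof}

Suppose now that $|T|$ is a compact PL $n$-manifold with boundary $|T_0|$. The image of $\psi$ meets only finitely many of the added open cells. We make $\psi$ PL over a central portion of each, by a homotopy within these cells. Over a small generic disc $\Delta$ in that portion, $\psi$ is a projection $W\times\Delta\to\Delta$, with $W$ a closed PL $(n-2)$-manifold. We call the components of $\psi^{-1}(\Delta)$ \emph{tubes}. If the cell belongs to $\sigma$, its tubes lie in the contractible set $\st\sigma$.

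\section{The Tether Lemma}

\begin{lemma}[Tether Lemma]\label{tether}
Let $N_0=W\times D$, where $W$ is a closed connected PL $(n-2)$-manifold. Let $o\in\partial N_0$ and $L\ge2$. There are compact PL $n$-manifolds $N_0\supset N_1\supset\dots\supset N_L$, each interior to its predecessor except that $N_1\cap\partial N_0=\{o\}$, with the following properties. Write $R_i=\operatorname{cl}(N_i-N_{i+1})$.
\begin{enumerate}
\item For $i\ge1$, $N_i$ is a regular neighborhood (with a spike to $o$ if $i=1$) of a connected spine, made of disjoint closed locally flat $(n-2)$-manifolds joined by arcs. Their meridians have order $\le2$ in $\pi_1R_{i-1}$.
\item For $i\ge2$, loops in $N_i$ contract in $N_{i-1}$.
\item There are a group $\Lambda$ and a map $\kappa:(R_1\cup\dots\cup R_{L-1},o)\to(K(\Lambda,1),*)$ with the following property. Let $Y$ be a CW complex. Given a loop $y:\partial D\to Y$, regarded also as a map on $\partial N_0$, attach a copy of $R_0$ to $Y\times K(\Lambda,1)$ by $(y,*)$ on $\partial N_0$ and by $(y(o),\kappa)$ on $\partial N_1$. After any finite number of such attachments, the inclusion of $Y\times*$ is injective on $\pi_1$.
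\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{[Crosscaps.]} The standard $\R P^2\subset\R^4$ has a meridian of order two in its complement. The same is true of $\R P^2\times S^{n-4}\subset\R^4\times S^{n-4}\subset\R^n$ when $n>4$. To \emph{crosscap} a connected codimension two submanifold is to form its connected sum with a small copy of this manifold. The connecting tube can miss a null-homotopy of the square of the meridian, since $n\ge4$. So the meridian of the sum has order $\le2$.

Let $g_1,\dots,g_m$ be involutions in some group. Crosscap $m$ parallel copies of $W$ in $W\times D$. The fundamental group of their complement has a homomorphism which kills $\pi_1W$ on the boundary, sends $\partial D$ to $g_1\cdots g_m$, and maps the $k$th peripheral subgroup onto $\langle g_k\rangle$. Away from the copies it is pulled back from the punctured disc. Near the $k$th copy it is given by linking number mod $2$, which is unaffected by a crosscap outside a small ball.

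\step{Construction of $N_1$.} Let $\Gamma=V\rtimes S_3$, where $V\subset\Z^3$ is the lattice of vectors with coordinate sum zero. This is the reflection group of an equilateral triangle, and it is generated by conjugates of the transposition $a=(12)$. The primitive vector $z=(1,1,-2)$ commutes with $a$. Write $z=g_1\cdots g_m$, where the $g_k$ are conjugates of $a$ which together generate $\Gamma$. Crosscapping gives $m$ submanifolds of $N_0$, and a homomorphism from the group of their complement onto $\Gamma$.

Because it is onto, we can join a point next to $o$ to each submanifold by an arc along which the peripheral subgroup maps onto $\langle a\rangle$ itself. The arcs can be taken disjoint except at that point. Let $N_1$ be a regular neighborhood of this spine, with a short spike to $o$. We have obtained
\[
\pi_1(R_0,o)\to\Gamma,\qquad \pi_1W\mapsto1,\quad \partial D\mapsto z,\quad \pi_1(\partial N_1,o)\to\langle a\rangle .
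\]

\step{Construction of $N_{i+1}$.} Apply \S5 to a triangulation of $(N_i,\partial N_i)$, with one disc $\Delta$ in each added cell. Replace each tube by two crosscapped copies of its core. Join all the copies by arcs in the pattern of a tree, and let $N_{i+1}$ be a regular neighborhood (a ball, if there are no tubes). This gives (1). It also gives (2), because each tube lies in a contractible subset of $N_i$.

Let $\mathcal E'$ be obtained from $\mathcal E^+$ by replacing each $\Delta$ with the cylinder (b). It is built from $\partial N_i$ by universally injective attachments. The map $\psi$ and the crosscap homomorphisms to $\Z/2*\Z/2$ give a map $R_i\to\mathcal E'$ fixing $\partial N_i$. Hence $(R_i,\partial N_i)$ is universally injective.

\step{About $\kappa$.} It follows that $(R_1\cup\dots\cup R_{L-1},\partial N_1)$ is universally injective. Attach this space to $K(\langle a\rangle,1)$ by the homomorphism $\pi_1\partial N_1\to\langle a\rangle$ above, and let $\Lambda$ be the resulting fundamental group. Then $\langle a\rangle\subset\Lambda$, and we have a map $\kappa$ which induces that homomorphism on $\partial N_1$.

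Let $y$ have order $k$ in $\pi_1Y$, with $k=0$ for infinite order. In $\Gamma_k=(V/kV)\rtimes S_3$, the elements $z$ and $a$ generate a copy of $\langle y\rangle\times\langle a\rangle$. By van Kampen's theorem, the group obtained by attaching $R_0$ maps to the amalgam
\[
(\pi_1Y\times\Lambda)*_{\langle y\rangle\times\langle a\rangle}\Gamma_k ,
\]
in which $\pi_1Y\times\Lambda$ embeds. For several attachments, amalgamate repeatedly.
\end{proof}

\section{Construction of the new stage}

We now begin the proof of the Refinement Lemma. Fix $(c,b,\eta)$ and $\epsilon$, and put $\theta=bc$.

\step{About the skeleta.} A \emph{color} is an element of $(\Z/20)^n$, and a \emph{palette} is a set of at most eight colors. For each color $i$ take a slightly displaced copy $\Sigma_i$ of the $2$-skeleton of a fine triangulation of $M$. We arrange that every map $D\to M$ can be moved into any prescribed $\Sigma_i$, changing its composite with $c$ by less than $\eta/2$. By general position, no three $\Sigma_i$ have a common point. Choose $\beta>0$ so small that
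\[
P(x)=\{i:d(x,\Sigma_i)<2\beta\}
\]
always has at most two elements, and that sets of diameter $\le2\beta$ have $c$-diameter $<\eta/10$ and $\theta$-diameter $<\epsilon$. Put $\mu=\beta/10$.

\step{About the holes.} Let $h>0$. For a palette $P$, let $E_k(P)\subset\R$ be the union of the intervals $[(m-1)h,(m+1)h]$ for which the integer $m$ is congruent mod $20$ to the $k$th coordinate of a color in $P$. Its components have length $\le16h$. So $\prod_kE_k(P)\subset\R^n$ is a disjoint union of boxes. Let $H_P$ be the union of those boxes which meet the compact set $M_*=\{|\theta|\le0.85\}\subset\R^n$. Fix $h$ so small that they have diameter $<\mu/2$.

Then $H_P\subset H_{P'}$ when $P\subset P'$, and the interiors of the sets $H_{\{i\}}$ cover $M_*$. By general position, a path or disc in $M$ can be pushed off $H_P$ by a move smaller than $\mu$, fixing any compact part that already misses $H_P$.

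Let $\eta'<\beta/1000$ be any number so small that each ball $B(x,400\eta')$ with $x\in M_*$ lies in some $H_{\{i\}}$. Take $\delta<\eta'/20$, and a triangulation $T$ of $M$ of mesh $<\delta$. Let $H_P^*$ be the union of the closed simplices meeting $H_P$. We take $T$ so fine that all components of all $H_P^*$ have diameter $<\mu$.

\step{About the routes.} A vertex $v$ of $T$ is \emph{$P$-good} if $|\theta(v)|\le0.8$, $v\notin H_P$, and $P$ contains every $i$ with $d(v,\Sigma_i)<\beta$. For each palette $P$ and each ordered pair of $P$-good vertices with $d(cv,cw)<3\eta$, fix a \emph{basic} path from $v$ to $w$ in $c^{-1}B(cv,5\eta)-H_P$. Such a path exists by (G2).

A path between $P$-good vertices is \emph{$P$-short} if it misses $H_P$ and is a product of at most three paths, each of them an edge of $T$ or basic for some palette. If it starts at $v$, it lies in $c^{-1}B(cv,12\eta)$. Two paths are \emph{close} if they can be parametrized so as to stay within $2\delta$ of each other.

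Let $\rho,\rho'$ be $P$-short paths from $v$ to $w$. By (G2), after pushing off $H_P$, the loop $\rho'\rho^{-1}$ is neutral in $U=c^{-1}B(cv,14\eta)-H_P$. So there are loops $\ell_1,\dots,\ell_m$ at $v$, of finite orders $e_1,\dots,e_m$ in $\pi_1U$, such that $\rho'\simeq\rho_m$ in $U$, where $\rho_0=\rho$ and $\rho_k=\ell_k\rho_{k-1}$. Choose finite chains of successively close paths from $v$ to $w$ in $U$, joining $\rho'$ to $\rho_m$ and joining each $\ell_k^{e_k}\rho_{k-1}$ to $\rho_{k-1}$.

Do this for all $P,\rho,\rho'$. The \emph{routes} are the short paths, the loops $\ell_k$, the paths $\ell_k^e\rho_{k-1}$ for $0\le e\le e_k$, the members of the chains, and the reverses of all these. There are finitely many routes, and:
\begin{itemize}
\item[(R1)] each has $c$-diameter $\le28\eta$, and so lies in $\{|\theta|\le0.81\}$;
\item[(R2)] a route starting at $v$ misses $H_{\{i\}}$ whenever $d(v,\Sigma_i)<\beta$.
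\end{itemize}

\step{Construction of $K$ and $r$.} Apply \S5 to $(T,\varnothing)$. In each cell belonging to a simplex $\sigma$, choose disjoint small discs $\Delta_\rho$, one for every route $\rho$ starting at a vertex of $\sigma$. This gives finitely many disjoint tubes in $M$. Each tube $N_0$ comes with a simplex $\sigma$ such that $N_0\subset\st\sigma$, and with a route $\rho$.

For each tube choose a PL arc $J:[0,1]\to M$ with $J(0)=o\in\partial N_0$ and $d(J(t),\rho(t))<2\delta$. The arcs are to be disjoint, and to meet the tubes only at their initial points. To achieve this, first choose arcs which leave the cores normally and otherwise miss them, and then shrink the discs $\Delta_\rho$.

Apply the Tether Lemma in each tube. Call $R_0$ the \emph{root}, and call $R_1,\dots,R_{L-1},N_L$ the \emph{layers}. The layers and the $\partial N_i$ are connected. Take a PL function $\lambda:N_0\to[0,1]$ which is $0$ on the root, $1$ on $N_L$ and $\frac{i-1}{L-1}$ on $\partial N_i$ for $i\ge1$, and which lies between its boundary values on each layer. Choose it together with a PL arc $I$ in $N_1$, starting at $o$ and crossing the layers in order, so that $\lambda I(t)=t$. Take $L$ so large that each layer has $J\lambda$-diameter $<\delta$.

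Define a PL map $\varphi:M\to M$ as follows. Outside the tubes it is the identity. On each $N_1$ it is $J\lambda$. On each root it is any extension with values in the contractible set $\st\sigma$.

Let $q:M\to K$ be the quotient map which identifies $I(t)$ with $J(t)$ for every tube. Then $K$ is a polyhedron and $\varphi=rq$ for a PL map $r:K\to M$.

\step{Construction of $u$ and $c'$.} Take disjoint thin balls $O=D^{n-1}\times[-1,1]$ whose axes are the arcs $I\cup J$, with $(0,t)=J(t)$ and $(0,-t)=I(t)$ for $t\ge0$. Enclose them in slightly larger disjoint balls $O^+$. These are to lie within $\delta$ of the axes, and to be so thin that any map of $D$ can be pushed off them by a move smaller than $\delta$. Let $k:M\to M$ project each $O$ onto its axis, and map the rest of $M$ homeomorphically onto the complement of the axes. We take $k$ homotopic to the identity with support in the balls $O^+$.

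Define $u:M\to K$ by $u=qk$ outside the balls $O$, and by
\[
u(x,t)=qJ\bigl(\max(|t|,1-|x|)\bigr)\qquad\text{on }O .
\]
A point inverse of $u$ is a point, a sphere $S^{n-2}$, a cylinder $S^{n-2}\times[0,1]$, or two balls joined by an arc. All of these are simply connected, as $n\ge4$. Put
\[
c'=ru .
\]
This map agrees with $\varphi$ outside the balls $O^+$. It fixes $\infty$, so the new stage satisfies (G1).

\begin{proof}[Proof of (G2)]
By (B), it is enough to treat $V=r^{-1}B(x,R)$ inside $V^+=r^{-1}B(x,R+\eta')$. Let $M_0$ be the closure of the complement of all the $N_1$, regarded as a subset of both $M$ and $K$. It contains the arcs $J$, and $r$ moves its points less than $2\delta$. Put $B'=B(x,R+3\delta)$.

The set $V$ is covered by $M_0\cap B'$ and the layers which meet $V$. Each such layer meets $M_0$ in a connected subset of $B'$, and it meets adjacent layers in connected sets that touch $J$. So in $V^+$, each point of $V$ is joined to $M_0\cap B'$, and each loop of $V$ is a product of conjugates of loops in $M_0\cap B'$ and loops in single layers meeting $V$. All the homotopies below stay in $V^+$, since $20\delta<\eta'$.

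A path in $B'$ can be pushed out of the manifolds $N_1$, so $M_0\cap B'$ lies in one component of $V^+$. A disc in $B'$ can be pushed out of them except for meridian discs. Thus loops in $M_0\cap B'$ are neutral, by Lemma \ref{tether}(1).

A loop in $R_i$ with $i\ge2$ contracts in $N_{i-1}$. Pushing the contraction out of $N_{i+1}$ in the same way shows that the loop is neutral in $R_{i-1}\cup R_i$. For $i=1$, use $\st\sigma$ in place of $N_{i-1}$, and push out of the $N_1$ of the other tubes as well. Finally, loops in $N_L$ contract in $N_{L-1}$.
\end{proof}

\begin{proof}[Proof of (i)]
On each $N_1$, slide $J\lambda$ along $J$ to the constant map $o$. The resulting map $N_0\to\st\sigma$ is homotopic rel $\partial N_0$ to the inclusion. So $\varphi\simeq\mathrm{id}$. Also $u\simeq qk\simeq q$, where the first homotopy is supported in the balls $O$ and runs along the arcs $qJ$. Hence $c'\simeq\varphi\simeq\mathrm{id}$. Each nonconstant track lies in $\st\sigma\cup O^+$ for a single tube, and (R1) gives the bound.
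\end{proof}

\begin{proof}[Proof of (ii)]
If $x\in M_*$, choose $i$ with $B(x,400\eta')\subset H_{\{i\}}$. Otherwise choose any $i$. Move $f$ into $\Sigma_i$, then off $B(x,200\eta')$, and then off all the balls $O^+$. Call the result $f'$. The last two moves together are smaller than $\beta/2$, so $d(cf,cf')<\eta$. Moreover $c'f'=\varphi f'$.

If $f'(D)$ meets a tube, the route of that tube starts within $\beta$ of $\Sigma_i$. The arc $J$ of the tube therefore misses $B(x,100\eta')$. This follows from (R2) if $x\in M_*$, and from (R1) otherwise. Every point of $\varphi f'(D)$ lies on such an arc or within $2\delta$ of $f'(D)$.
\end{proof}

\section{Discs follow routes}

Let $F:D\to K$ be a PL map and put $g=rF$. Assume that $|\theta g|\ge0.9$ on $\partial D$. A path $\omega$ in $D$ \emph{follows} a path $\rho$ in $M$ if there is a map $\lambda:[0,1]\to[0,1]$ fixing $0$ and $1$ such that $d(g\omega(t),\rho\lambda(t))<2\delta$ for all $t$.

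Form a finite complex $\tilde T$ with one simplex $(\sigma,C)$ for each $\sigma\in T$ and each component $C$ of $g^{-1}(\st\sigma)$. Its face over $\tau<\sigma$ is $(\tau,C')$, where $C'\supset C$. Then $g$ lifts to a map $\tilde g:D\to\tilde T$. Call a vertex $(v,C)$ an \emph{anchor} if every route starting at $v$ is followed by some path starting in $C$. Let $\tilde T_a$ consist of the simplices all of whose vertices are anchors. No route starts where $|\theta|>0.8$, so $\tilde g(\partial D)\subset\tilde T_a$.

\begin{proposition}[Anchor Proposition]\label{anchor}
The loop $\tilde g|\partial D$ contracts in $\tilde T_a$.
\end{proposition}

\begin{proof}
Define $\Psi:K\to\mathcal E^+$ to be $\psi r$ outside the interiors of the roots. On the frontier $\partial N_0\cup\partial N_1$ of a root, this map has values in the corresponding circle $\partial\Delta_\rho$. Extend it over the root with values in $\Delta_\rho$. Only interior points of roots are sent into the open discs. Also $\Psi(r^{-1}\tau)\subset\mathcal E_\tau^+$ for every simplex $\tau$, because $r$ maps a root into its set $\st\sigma$.

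Assemble copies of the pieces $\mathcal E_\sigma\subset\mathcal E_\sigma^+$ according to $\tilde T$, obtaining complexes $\tilde{\mathcal E}\subset\tilde{\mathcal E}^+$. Then $\psi$ lifts to $\tilde\psi:\tilde T\to\tilde{\mathcal E}^+$, and $\Psi F$ lifts to a map $\Phi:D\to\tilde{\mathcal E}^+$ which equals $\tilde\psi\tilde g$ on $\partial D$.

For each tube, call a component of $F^{-1}(qN_0)$ \emph{long} if it meets $F^{-1}(qN_L)$, and \emph{short} otherwise. These components miss $\partial D$. A \emph{sheet} is a component of the preimage under $F$ of the interior of a root. It is long or short according to the component containing it.

Suppose $\Phi$ maps a long sheet into a copy of $\Delta_\rho$ in a cell belonging to $(\sigma,C)$. Then the sheet lies in $C$. A path in the long component from the sheet to $F^{-1}(qN_L)$ follows $\rho$, as the function $\lambda$ of the tube shows.

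Now let $(\sigma,C)$ be a simplex outside $\tilde T_a$. Some route $\rho$ starting at one of its vertices is not followed by any path starting in $C$. Remove the open disc $\Delta_\rho$ from each cell belonging to $(\sigma,C)$. Do this for all such simplices, and call the remaining space $Y$. By the previous paragraph, $\Phi$ maps the complement $D_0$ of the short sheets into $Y$.

For each tube take the map $\kappa$ of Lemma \ref{tether}(3), deformed to be constant on the arc $I$. We may use a single group $\Lambda$ for all tubes, namely the product of their groups. The amalgam argument for (3) is unchanged by this. Define $\kappa':D_0\to K(\Lambda,1)$ to be $\kappa F$ at those points of short components which map to layers, and to be $*$ elsewhere. This is continuous, since the frontier of $qN_0$ in $K$ is $\partial N_0\cup J$.

On the frontier of a short sheet, $(\Phi,\kappa')$ is the composite of $F$ with an attaching map of the kind in Lemma \ref{tether}(3), whose loop $y$ is a copy of some $\partial\Delta_\rho$. Attach one root to $Y\times K(\Lambda,1)$ for each short sheet. Then $(\Phi,\kappa')$ extends over $D$, and $\kappa'$ is constant on $\partial D$. Hence $\Phi|\partial D$ contracts in $Y$.

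The space $Y$ deformation retracts to $\tilde{\mathcal E}\cup\tilde{\mathcal E}^+_a$, where $\tilde{\mathcal E}_a^+$ is the part of $\tilde{\mathcal E}^+$ over $\tilde T_a$. This union is built from $\tilde{\mathcal E}_a^+$ by attaching universally injective pairs $(\mathcal E_\sigma,\mathcal E_{\partial\sigma})$. So $\tilde\psi\tilde g|\partial D$ contracts in $\tilde{\mathcal E}_a^+$. Finally map $\tilde{\mathcal E}_a^+$ to $\tilde T_a$, sending each piece into its simplex. The composite of this map with $\tilde\psi$ preserves simplices, and so is homotopic to the identity.
\end{proof}

\section{Transfer of signs}

It remains to prove (iii). Let $(f_1,f_2,\sg)$ be an $s$-separation of the new stage. Approximate $uf_i$ by PL maps $F_i$ such that $g_i=rF_i$ is within $\delta$ of $c'f_i$. Then \S8 applies to both discs, giving complexes $\tilde T_1$ and $\tilde T_2$. The sign $\sg(p,q)$ is defined whenever $d(g_1p,g_2q)<10\delta$. The crossing fact gives:
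\begin{itemize}
\item[($*$)] If paths $\omega_1,\omega_2$ in the two discs follow equal or close paths, then
\[
\sg(\omega_1(0),\omega_2(0))=\sg(\omega_1(1),\omega_2(1)).
\]
\end{itemize}

Let $a=(v,C_a)$ and $b=(w,C_b)$ be anchors of the first and second disc, and let $\rho$ be a route from $v$ to $w$. There is a path $\omega_1$ following $\rho$ which starts in $C_a$, and a path $\omega_2$ following $\rho$ which ends in $C_b$. Let $[a,b;\rho]$ be the common sign in ($*$). Since $C_a$ and $C_b$ are connected, the left side of ($*$) does not depend on $\omega_1$, and the right side does not depend on $\omega_2$. So this sign is well defined.

\begin{lemma}\label{signs}
\textup{(1)} If $C_a$ meets $C_{a'}$, $C_b$ meets $C_{b'}$, and $\rho$ is close to $\rho'$, then $[a,b;\rho]=[a',b';\rho']$.

\textup{(2)} Let $\alpha$ be a route from the vertex of $a'$ to that of $a$. For $k=1,2$, let $\rho_k$ be a route from the vertex of $a$ to that of $b_k$, such that $\alpha\rho_k$ is also a route. Then the matrix with rows $([a,b_k;\rho_k])_k$ and $([a',b_k;\alpha\rho_k])_k$ is not alternating.
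\end{lemma}

\begin{proof}
(1) Apply ($*$) to a path following $\rho$ which starts in $C_a$ and a path following $\rho'$ which ends in $C_{b'}$. The initial sign is $[a',b';\rho']$, because $C_a\cup C_{a'}$ is connected. Likewise the final sign is $[a,b;\rho]$.

(2) Take $p\in C_a$, and let $p'$ be the end of a path following $\alpha$ from $C_{a'}$. Let $\omega$ follow $\alpha\rho_k$ in the second disc and end in $C_{b_k}$. Let $\lambda$ be its time function, with the junction of $\alpha$ and $\rho_k$ at $\lambda=\frac12$. Let $t_0$ and $t_1$ be the first and last points of $\lambda^{-1}(\frac12)$. Then $\omega|[0,t_0]$ follows $\alpha$, and $\omega|[t_1,1]$ follows $\rho_k$. Hence
\[
\sg(p',\omega(t_0))=[a',b_k;\alpha\rho_k],\qquad \sg(p,\omega(t_1))=[a,b_k;\rho_k].
\]

We claim that $\sg(p,\omega(t))$ is constant on $\lambda^{-1}(\frac12)$. It is locally constant there, so we need only compare the two ends of a complementary interval. Suppose $\lambda>\frac12$ on that interval. From either end to a point where $\lambda$ is maximal, $\omega$ follows one and the same initial segment of $\rho_k$. So does an initial part of a path following $\rho_k$ from $C_a$. Two applications of ($*$) show that the signs at the ends agree. If $\lambda<\frac12$ on the interval, use the route $\alpha^{-1}$ in place of $\rho_k$. This proves the claim.

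Put $q_k=\omega(t_0)$. Our matrix is the matrix of $\sg$ on $\{p,p'\}\times\{q_1,q_2\}$, so (S3) applies.
\end{proof}

\step{Independence of the route.} Suppose the vertices $v,w$ of $a,b$ are $P$-good and $d(cv,cw)<3\eta$. We claim that $[a,b;\rho]$ is the same for all $P$-short paths $\rho$ from $v$ to $w$.

In the notation of \S7, consider the signs $[a,b;\ell_k^e\rho_{k-1}]$ for $0\le e\le e_k$. The first and last agree, by Lemma \ref{signs}(1) and the chosen chain. If the sequence were not constant, it would contain both a step from $+$ to $-$ and a step from $-$ to $+$. This contradicts Lemma \ref{signs}(2), with $a'=a$, $b_1=b_2=b$ and $\alpha=\ell_k$. Thus $\rho_{k-1}$ and $\rho_k$ give the same sign. So do $\rho_m$ and $\rho'$, by the other chain. The claim follows.

Write $[a,b]$ for the common value. It is unchanged when $P$ is enlarged, provided $v$ and $w$ remain good, because a basic path for the larger palette is short for both.

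\step{Signs at good points.} By Proposition \ref{anchor}, $\tilde g_i|\partial D$ extends to a PL map of $D$ into the anchor subcomplex of $\tilde T_i$. Let $y_i:D\to M$ be its projection. Call a point of this new disc \emph{$P$-good} if the closed simplex of $T$ carrying its image misses $H_P$ and has $P$-good vertices. For $P$-good points $p,q$ with $d(cy_1p,cy_2q)<\frac54\eta$, put
\[
[p,q]=[a,b],
\]
where $a$ and $b$ are vertices of their carriers in $\tilde T_1$ and $\tilde T_2$.

The choice of vertices does not matter. Adjacent anchors have intersecting components, and adding an edge at either end of a basic path gives a close $P$-short path, so Lemma \ref{signs}(1) applies. It follows that $[p,q]$ is locally constant on these pairs. It has no alternating matrix on them, by Lemma \ref{signs}(2) with $\alpha,\rho_1,\rho_2$ basic.

\step{Going around the holes.} We must now extend the signs to all points. Fix one disc, and write $y$ for $y_i$. The \emph{hull} of a subcontinuum of $D$ is its union with the bounded components of its complement in $\R^2$. The hulls of two disjoint continua are disjoint or strictly nested.

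Call the components of $y^{-1}(H_P^*)$ \emph{clusters}. They miss $\partial D$ and have $y$-diameter $<\mu$. Let $U_P$ be the component of $D-y^{-1}(H_P^*)$ containing $\partial D$. Its complement is the disjoint union of the hulls of the outermost clusters. Each such hull has a disc neighborhood whose boundary lies in $U_P$, arbitrarily near the cluster. Making detours along these circles, we obtain:
\begin{itemize}
\item[($**$)] If two points of $U_P$ are joined by a path whose $y$-image is within $5\mu$ of a point $x$, they are joined in $U_P$ by a path whose $y$-image is within $7\mu$ of $x$.
\end{itemize}

The hull of a cluster may have a large image, so we cut the disc down. Triangulate $D$ so that all clusters, for all palettes, are subcomplexes, and so that each simplex has $y$-diameter $\le\mu$. A \emph{screen} is a connected subcomplex of $y$-diameter $\le\mu$. For each simplex $\tau$ choose a screen $S_\tau$ whose hull contains $\tau$ and is maximal among the hulls of screens. These screens have three properties.
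\begin{itemize}
\item If $\tau$ meets $\tau'$, then $S_\tau$ meets $S_{\tau'}$, by maximality.
\item $S_\tau$ contains $\tau\cap\partial D$.
\item $S_\tau$ meets the closure of every $U_P$. For if it misses $U_P$, it lies in the hull of an outermost cluster. The two hulls are then equal, and $S_\tau$ contains their frontier.
\end{itemize}

Send the barycenter of each $\tau$ to a point of $y(S_\tau)$. Extend over the barycentric subdivision, mapping each simplex into the convex hull of the images of its vertices. This gives a map $\bar f:D\to M$. If $p$ has carrier $\tau$, then $y(S_\tau)$ lies within $3\mu$ of $\bar f(p)$.

A \emph{$P$-representative} of $p$ is a point of $U_P$ joined to $S_\tau$ by a path of $y$-diameter $<\mu$. Representatives exist by the third property. By the first property and ($**$), any $P$-representatives of $p$ and of a point sufficiently near $p$ are joined by a path in $U_P$ whose image is within $7\mu$ of $\bar f(p)$. If $P\supset P(\bar f(p))$ and $|\theta\bar f(p)|\le0.78$, every point of such a path is $P$-good.

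\begin{proof}[Proof of (iii)]
We have obtained maps $\bar f_1,\bar f_2:D\to M$. On $\partial D$, the map $\bar f_i$ is within $3\mu+\delta$ of $c'f_i$. So (S1) holds for the old stage with $s+\epsilon$.

Suppose $d(c\bar f_1p,c\bar f_2q)<\eta$ and $|\theta\bar f_1p|<0.75$. Choose a palette $P\supset P(\bar f_1p)\cup P(\bar f_2q)$ and $P$-representatives $p^*,q^*$. Give $(p,q)$ the sign $[p^*,q^*]$.

The paths just described show that this sign does not depend on the representatives. It does not depend on $P$, since a representative for a palette is also one for every smaller palette. Each of the sets $P(x)$ has at most two colors, so any four points can be treated with a single palette. The sign is therefore locally constant and has no alternating matrix.

By its definition, this sign is a value $\sg(p_0,q_0)$ with $c'f_1(p_0)$ within $4\mu+3\delta<\beta$ of $\bar f_1(p)$. Hence it satisfies (S2) with $s+\epsilon$. In particular it is $+$ where $|\theta\bar f_1p|\ge0.6$. Extend it by $+$ to the pairs with $|\theta\bar f_1p|\ge0.75$. It remains locally constant, and a matrix with a row $(+,+)$ is not alternating. This is an $(s+\epsilon)$-separation of the old stage.
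\end{proof}

This completes the proof of the Refinement Lemma, and with it the Main Theorem.

\section{Concerning dimension three}

The method gives nothing for decompositions of $\R^3$. Open subsets of $S^3$ have torsion-free fundamental groups, so a neutral loop there is null-homotopic, and there is no analogue of the crosscaps of \S6. We do not know whether $(\R^3/G)\times\R$ is homeomorphic to $\R^4$ for every cellular decomposition $G$ of $\R^3$.

\end{document}
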